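\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}
\newtheorem{defi}{Definition}

\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bo}{\mathbf{o}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}

\title{A Polynomial-Time Decidable Dichotomy Theorem on Directed\\
Graph Homomorphisms and \#CSP with Non-negative Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a non-negative algebraic matrix $\bA$, the partition function $Z_\bA$ of directed graph homomorphisms is either computable in polynomial time or \#P-hard. Cai and Chen showed that one can decide which case holds. The criterion was later placed in NP for all counting constraint satisfaction problems (\#CSP) with non-negative weights. We prove that it is in P, with the domain, the arities and the weights all part of the input. The proof has two parts. The first is a polynomial-time algorithm that constructs a Mal'tsev polymorphism of a relational structure whenever one exists. This also gives a uniform polynomial-time algorithm for Mal'tsev CSPs. The second shows that the automorphisms of a tractable language can be built greedily, with color refinement as a guide.
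\end{abstract}

\section{Introduction}

Counting homomorphisms into a fixed weighted graph is a setting in which the boundary between easy and hard problems is known exactly. Let $\bA$ be a $d\times d$ matrix. For a directed graph $G=(V,E)$, possibly with loops and parallel edges, put
\[
Z_\bA(G)=\sum_{\sigma:V\to[d]}\ \prod_{uv\in E}A_{\sigma(u),\sigma(v)} .
\]
Suitable choices of $\bA$ count independent sets, proper colorings, and the homomorphisms into any given directed graph. Replacing $\bA$ by a finite set $\cF$ of functions of arbitrary arities gives the problem $\#\mathrm{CSP}(\cF)$.

A dichotomy theorem supplies a criterion such that the problem is in polynomial time when the criterion holds and is \#P-hard when it fails. This raises a second question, in which $\bA$ or $\cF$ is the input: how hard is it to check the criterion? The known answers depend on whether the matrix is symmetric.

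\medskip
\noindent\textbf{Symmetric matrices:}\\
Dichotomies were obtained for $\{0,1\}$ entries by Dyer and Greenhill \cite{DG}, for non-negative entries by Bulatov and Grohe \cite{BG}, for real entries by Goldberg, Grohe, Jerrum and Thurley \cite{GGJT}, and for complex entries by Cai, Chen and Lu \cite{CCL13}. Each criterion can be checked in time polynomial in the size of $\bA$.

\medskip
\noindent\textbf{General matrices and \#CSP:}\\
Dyer, Goldberg and Paterson \cite{DGP} gave a polynomial-time criterion for acyclic directed graphs. Bulatov \cite{Bul} classified all unweighted \#CSP, by a criterion that was not known to be decidable. Cai and Chen \cite{CC10} proved a dichotomy for all non-negative matrices, together with a finite procedure for checking it.

Dyer and Richerby \cite{DR} then showed that the criterion for unweighted \#CSP is in NP, and pointed to its complexity as a problem of independent interest. Cai, Chen and Lu \cite{CCL16} extended the dichotomy and the NP bound to non-negative weights; their criterion is called \emph{balance}. The NP certificates are automorphisms of a power of the language. This ties the test to graph isomorphism, for which the best known algorithm takes quasi-polynomial time \cite{Babai}. To our knowledge no polynomial-time test was known, even for a single non-negative matrix. For complex weights the dichotomy is due to Cai and Chen \cite{CC17}, and Liu and Meng \cite{LM} recently proved it decidable by a procedure that uses exhaustive search.

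\medskip
\noindent\textbf{Mal'tsev polymorphisms:}\\
The supports of a balanced language have a Mal'tsev polymorphism. If such an operation is \emph{given}, the algorithm of Bulatov and Dalmau \cite{BD} solves the decision CSP in polynomial time. Whether this can be done when only the relations are given is a well-known open problem, equivalent to finding the operation in polynomial time \cite{CL,BW}. It was settled for directed graphs \cite{CEJN} and for conservative languages \cite{Car}. Deli\'c and Syed \cite{DS} recently announced a polynomial-time test for the \emph{existence} of a Mal'tsev polymorphism. As observed in \cite{Univ}, a uniform CSP algorithm would follow if the operation could also be found. We do not use their result.

\medskip
In this paper we show that \emph{balance can be decided in deterministic polynomial time} (Theorem~\ref{thm:main}). Thus the dichotomy of \cite{CC10} is polynomial-time decidable, and so are the more general dichotomies of \cite{Bul,DR,CCL16}. On the way we find Mal'tsev polymorphisms in polynomial time (Theorem~\ref{thm:maltsev}). We also obtain one algorithm that evaluates all the tractable partition functions in time polynomial in the language and the instance together (Theorem~\ref{thm:count}). We have not optimized the exponents, and we make no claim about negative or complex weights.

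\subsection{Intuition of the Algorithm: Greedy Extension}

Our certificate of balance is a single automorphism of the fourth power of $\cF$ with certain prescribed values. The following example shows why such an automorphism might be hard to find, and why it is not.

Let $M$ be a matrix of positive integers, and let $D$ consist of the triples $(i,j,k)$ with $1\le k\le M_{i,j}$. Take two equivalence relations on $D$, ``same $i$'' and ``same $j$''. This language has a Mal'tsev polymorphism for every $M$. Its automorphisms induce exactly the row and column permutations that preserve $M$. With entries in $\{1,2\}$ this is already the automorphism problem for bipartite graphs, so a Mal'tsev polymorphism is not enough.

If the language is balanced, however, then $M$ has rank one, and so it is determined by its row and column sums. Color each row and each column by its sum. Now \emph{every} color-preserving choice of permutations lifts to an automorphism, and no backtracking is needed.

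The same is true in general. We compute a coloring of the domain and prove that a partial map of a balanced language extends to an automorphism whenever it preserves colors and extends, in both directions, to an endomorphism of the supports. The latter condition is a decision CSP. We may therefore assume that $\cF$ is balanced, build the certificate one value at a time, and verify it at the end. If the construction fails, the assumption was false.

\subsection{Proof Sketch}

There are three steps.

First, we express the block-rank-$1$ property by one identity of degree four and turn it into the automorphism criterion (Appendix~\ref{app:criterion}). This is a variant of the criteria in \cite{DR,CCL16}. Like them, and like the test in \cite{LM}, it rests on a counting argument of Lov\'asz \cite{Lov}.

Second, we solve the decision CSPs without being given a Mal'tsev polymorphism (Appendix~\ref{app:maltsev}). We show that an instance whose variables have at most $k$ possible values reduces to polynomially many instances whose variables have fewer. Applying this reduction recursively would take too long. Instead we apply it to the instance that describes the polymorphism itself, restricted to triples with at most $k$ candidate values. The solution is a partial polymorphism. We store it, and the Bulatov--Dalmau algorithm uses it to answer the queries of the next level directly. Reusing polymorphisms found earlier is an idea of Carbonnel \cite{Car} for conservative languages. Learning a relation on quotient domains by solving smaller instances occurs in Zhuk's algorithm \cite{Zhuk}. We represent this relation by branching programs, so we never need to know the algebraic structure of the quotients.

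Third, we justify the greedy construction (Appendix~\ref{app:homog}). We label pairs by their type under endomorphisms and run color refinement \cite{WL}. A weighted form of the counting recurrence of \cite{DR} shows that every one-variable marginal of every instance is constant on color classes. A product formula, in the spirit of the vector representations of \cite{CCL16}, extends this to several variables. Lov\'asz's argument then produces the automorphism.

\section{Preliminaries}\label{sec:prelim}

A \emph{language} $\cF$ over a finite nonempty set $D$ is a finite list of functions $f:D^r\to\mathbb{R}_{\ge0}$, $r\ge1$, with algebraic values. As an input, it is described by listing $D$ and, for each $f$, the tuples of its support $\supp f$ with their values. Full tables may be used instead. A value is given by its minimal polynomial and an isolating rational interval. The only arithmetic in our test is to compare two products of four values for equality, which takes polynomial time \cite{BPR}.

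An \emph{instance} $I$ has a finite nonempty set $V$ of variables and a multiset of constraints $(f,\by)$, where $f\in\cF$ and $\by$ is a tuple of variables of the right length. Tuples of variables may contain repetitions. The weight of $\sigma:V\to D$ is $\prod_{(f,\by)}f(\sigma(\by))$, and $\sigma$ is a \emph{solution} if its weight is positive. We write $Z(I)$ for the total weight, and $Z(I;\by=\ba)$ for the total weight of those $\sigma$ with $\sigma(\by)=\ba$. The problem $\#\mathrm{CSP}(\cF)$ is to compute $Z(I)$. For $\cF=\{\bA\}$ this is $Z_\bA$.

A non-negative matrix $M$ is \emph{block-rank-$1$} if any two rows whose supports meet are proportional. Equivalently, after its zero rows and columns are deleted, it is a direct sum of positive rank-one blocks, up to the order of rows and columns. It is also equivalent that, for all rows $a,b$ and columns $c,e$,
\begin{equation}\label{eq:quartic}
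M(a,c)\,M(a,c)\,M(b,c)\,M(b,e)=M(a,c)\,M(a,e)\,M(b,c)\,M(b,c).
\end{equation}
Indeed, the difference of the two sides is $M(a,c)M(b,c)$ times a $2\times2$ minor.

\begin{defi}[Balance]
$\cF$ is \emph{balanced} if, for every instance $I$ and all tuples of variables $\by,\bz$, the matrix $M(\ba,\bb)=Z(I;\by=\ba,\bz=\bb)$ is block-rank-$1$.
\end{defi}

In \cite{CCL16} the variables of $\by,\bz$ are required to be distinct. The two definitions agree. Repetitions within one tuple only add zero rows or columns. If the tuples share variables, then $M$ is a direct sum over the values of the shared variables, and each summand is a single row, a single column, or a submatrix of a matrix with distinct variables.

\begin{theo}[Cai, Chen and Lu \cite{CCL16}]\label{thm:ccl}
If $\cF$ is balanced, then $\#\mathrm{CSP}(\cF)$ is in polynomial time. Otherwise it is \#P-hard.
\end{theo}

A \emph{Mal'tsev operation} is a map $\varphi:D^3\to D$ with $\varphi(a,b,b)=\varphi(b,b,a)=a$. It \emph{preserves} a relation if applying it entrywise to three tuples of the relation gives another such tuple. It is a \emph{polymorphism} of a set of relations if it preserves each of them. It always preserves singletons. A relation $T$ preserved by $\varphi$ is \emph{rectangular}: however its coordinates are split into two groups,
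\begin{equation}\label{eq:rect}
(a,c),\ (b,c),\ (b,e)\in T\quad\Longrightarrow\quad(a,e)\in T,
\end{equation}
as one sees by applying $\varphi$ to these three tuples. We use the following theorem in the form where the operation is part of the input; see \cite{CL}, where this is called semiuniformity.

\begin{theo}[Bulatov and Dalmau \cite{BD}]\label{thm:bd}
Given a set $D$, the table of a Mal'tsev operation $\varphi$ on $D$, and a CSP instance whose constraints are unary and binary relations preserved by $\varphi$, one can decide whether the instance has a solution in time polynomial in $|D|$ and the size of the instance.
\end{theo}

It is convenient to treat domain elements and weighted tuples alike. The set $X$ of \emph{objects} of $\cF$ is the disjoint union of $D$ and the sets $\{f\}\times\supp f$, $f\in\cF$. We call these sets the \emph{sorts}. Put $w(a)=1$ for $a\in D$ and $w(f,\bt)=f(\bt)$. The weight $w(\by)$ of a tuple of objects is the product of the weights of its entries.

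Let $N$ be the number of variables plus the number of constraints of an instance $I$. A solution $\sigma$ assigns the object $\sigma(x)$ to each variable $x$ and the object $(f,\sigma(\by))$ to each constraint $(f,\by)$. Listing the variables and constraints in any fixed order, we obtain a relation $R_I\subseteq X^N$. Its tuples are in weight-preserving bijection with the solutions. We write $\pr$ for projection onto a list of coordinates.

An \emph{endomorphism} is a map $g:D\to D$ that sends each $\supp f$ into itself; it need not preserve weights. It acts on objects by $g(f,\bt)=(f,g(\bt))$. An \emph{automorphism} is a permutation $\pi$ of $D$ with $f(\pi(\bt))=f(\bt)$ for all $f$ and $\bt$. For tuples of objects, write $\ba\equiv\bb$ if some endomorphism sends $\ba$ to $\bb$ and some endomorphism sends $\bb$ to $\ba$. A relation on $X$ is \emph{invariant} if every endomorphism maps it into itself. An invariant relation is a union of $\equiv$-classes. Every projection of $R_I$ is invariant.

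\begin{defi}[Stable coloring]
A coloring $\chi$ of $X$ is \emph{stable} if, whenever $\chi(v)=\chi(v')$, we have $w(v)=w(v')$ and
\[
\big|\{u:(u,v)\in C,\ \chi(u)=\kappa\}\big|=\big|\{u:(u,v')\in C,\ \chi(u)=\kappa\}\big|
\]
for every $\equiv$-class $C$ of pairs of objects and every color $\kappa$.
\end{defi}

Given $\equiv$ on pairs, we compute a stable coloring by \emph{color refinement}. Start with the partition of $X$ by weight. In each round, split the classes according to all the counts above, and stop when nothing changes. There are at most $|X|$ rounds. An automorphism preserves $w$ and maps each $\equiv$-class onto itself. By induction on the rounds, it preserves the color of every object.

Finally, the \emph{fourth power} $\cF^{\otimes4}$ is the language over $D^4$ with one function $f^{\otimes4}$ for each $f\in\cF$. Viewing a tuple over $D^4$ as four tuples $\bt^1,\dots,\bt^4$ over $D$, we put $f^{\otimes4}(\bt^1,\dots,\bt^4)=\prod_jf(\bt^j)$. An instance of $\cF$ is also an instance of $\cF^{\otimes 4}$, and
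\begin{equation}\label{eq:power}
Z_{\cF^{\otimes4}}\big(I;\by=(\ba^1,\dots,\ba^4)\big)=\prod_{j=1}^4Z_\cF(I;\by=\ba^j).
\end{equation}
By \eqref{eq:quartic} and \eqref{eq:power}, if $\cF$ is balanced then so is $\cF^{\otimes4}$. Storing its values as formal products, we can write down $\cF^{\otimes4}$ in polynomial time.

\section{Main Theorems}

\begin{theo}[Polynomial-Time Decidability]\label{thm:main}
There is a deterministic polynomial-time algorithm that, given a domain $D$ and a non-negative algebraic language $\cF$ over $D$, decides whether $\cF$ is balanced.
\end{theo}

By Theorem~\ref{thm:ccl}, the algorithm determines which side of the dichotomy $\#\mathrm{CSP}(\cF)$ is on. In particular, it classifies $Z_\bA$ in time polynomial in the size of the non-negative matrix $\bA$.

\begin{theo}[Uniform Tractability]\label{thm:count}
There is a deterministic algorithm that, given a balanced language $\cF$ and an instance $I$, computes $Z(I)$ in time polynomial in their total size. Here the weights are rational, or are written in the power basis of one number field given with the input.
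\end{theo}

Both theorems use the following result, which we prove in Appendix~\ref{app:maltsev}.

\begin{theo}[Finding Mal'tsev Polymorphisms]\label{thm:maltsev}
Given $D$ and a finite set $\Gamma$ of relations on $D$, listed by their tuples, one can find a Mal'tsev polymorphism of $\Gamma$, or report that there is none, in deterministic polynomial time. If there is one, then satisfiability of instances over $\Gamma$, with any variables pinned to constants, can be decided in time polynomial in the total size of $D$, $\Gamma$ and the instance.
\end{theo}

We state three lemmas, whose proofs are in the appendices, and then derive Theorems~\ref{thm:main} and~\ref{thm:count}.

\subsection{Balancing Automorphisms and Homogeneity}

\begin{defi}
A \emph{balancing automorphism} for $\cF$ is an automorphism $\pi$ of $\cF^{\otimes4}$ such that
\[
\pi(a,a,b,b)=(a,a,b,b)\quad\text{and}\quad\pi(c,c,c,e)=(c,e,c,c),\qquad\text{for all }a,b,c,e\in D.
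\]
\end{defi}

\begin{lemm}[Criterion]\label{lem:criterion}
$\cF$ is balanced if and only if it has a balancing automorphism. In that case the supports of its functions have a common Mal'tsev polymorphism.
\end{lemm}

\begin{lemm}[Homogeneity]\label{lem:homog}
Let $\cF$ be balanced and let $\chi$ be a stable coloring of its objects. If $\ba,\bb\in D^k$ satisfy $\ba\equiv\bb$ and $\chi(a_i)=\chi(b_i)$ for all $i$, then some automorphism of $\cF$ sends $\ba$ to $\bb$.
\end{lemm}

The third lemma is a weighted form of the counting step of Dyer and Richerby \cite{DR}. Fix an instance $I$ and an order of the coordinates of $R=R_I\subseteq X^N$. For $0\le i<j\le N$ and $v\in X$, let
\[
W_{i,j}(v)=\sum_{\by\in X^i:\ (\by,v)\in\pr_{1,\dots,i,j}R}w(\by).
\]
Thus $W_{0,j}$ is the indicator of $\pr_jR$, and each $W_{i,j}$ is positive exactly on $\pr_jR$. For $i\ge1$, write $u\sim_{i,j}u'$ if $(\by,u,v)$ and $(\by,u',v)$ both lie in $\pr_{1,\dots,i,j}R$ for some $\by\in X^{i-1}$ and $v\in X$. Let $\nu_{i,j}(u)$ be the number of $u'$ with $u\sim_{i,j}u'$.

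\begin{lemm}[Recurrence]\label{lem:rec}
If $\cF$ is balanced, then for $1\le i<j\le N$ and $v\in\pr_jR$,
\begin{equation}\label{eq:rec}
W_{i,j}(v)=W_{i-1,j}(v)\cdot
\frac{\sum_{u:(u,v)\in\pr_{i,j}R}\ W_{i-1,i}(u)\,w(u)}
{\sum_{u:(u,v)\in\pr_{i,j}R}\ W_{i-1,i}(u)/\nu_{i,j}(u)}.
\end{equation}
\end{lemm}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\cG=\cF^{\otimes4}$. In this proof, objects, endomorphisms and $\equiv$ all refer to $\cG$. Let $\bp,\bq,\bq'$ be the tuples over $D^4$ that list $(a,a,b,b)$, $(a,a,a,b)$ and $(a,b,a,a)$, respectively, as $(a,b)$ runs through $D^2$ in a fixed order. An automorphism of $\cG$ is balancing exactly when it sends $(\bp,\bq)$ to $(\bp,\bq')$. The algorithm is as follows.

\begin{enumerate}
\item Use Theorem~\ref{thm:maltsev} to find a Mal'tsev polymorphism of the supports of $\cG$. Reject if there is none.
\item Compute $\equiv$ on pairs of objects, and compute a stable coloring $\chi$ by color refinement.
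\item Set $\ba=(\bp,\bq)$ and $\bb=(\bp,\bq')$. For each $z\in D^4$ in turn, look for $z'\in D^4$ with
\[
\chi(z')=\chi(z)\quad\text{and}\quad(\ba,z)\equiv(\bb,z').
\]
Reject if there is none. Otherwise choose any such $z'$, set $\pi(z)=z'$, and append $z$ to $\ba$ and $z'$ to $\bb$.
\item Accept if and only if $\pi$ is a balancing automorphism.
\end{enumerate}

Consider the running time. The endomorphisms of $\cG$ are the solutions of the instance with variable set $D^4$ and a constraint $(g,\bt)$ for every $g\in\cG$ and $\bt\in\supp g$. Prescribing the image of an object, within its sort, amounts to pinning variables. After Step~1, each test of $\equiv$ therefore takes polynomial time by Theorem~\ref{thm:maltsev}. There are polynomially many objects and hence polynomially many tests. In Step~4 it suffices to check that $\pi$ is a bijection with the prescribed values and that it preserves the weight of every tuple in every support.

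If the algorithm accepts, then $\cF$ is balanced by Lemma~\ref{lem:criterion}. Conversely, suppose that $\cF$ is balanced. Then $\cG$ is balanced, so Step~1 succeeds. We claim that throughout Step~3 some automorphism $\rho$ of $\cG$ sends $\ba$ to $\bb$.

This holds at the start by Lemma~\ref{lem:criterion}. Suppose it holds when $z$ is considered. Automorphisms preserve $\chi$, so corresponding entries of $\ba$ and $\bb$ have the same color. Also $z'=\rho(z)$ meets both conditions, so the algorithm does not reject. Whichever $z'$ it chooses, Lemma~\ref{lem:homog}, applied to $\cG$, gives an automorphism sending $(\ba,z)$ to $(\bb,z')$. This proves the claim.

At the end $\ba$ contains every element of $D^4$, so $\rho=\pi$. Hence $\pi$ is a balancing automorphism and the algorithm accepts. \qed

\subsection{Proof of Theorem \ref{thm:count}}

By Lemma~\ref{lem:criterion}, Theorem~\ref{thm:maltsev} applies to the supports of $\cF$. Membership in $\pr_jR$ or $\pr_{i,j}R$ is satisfiability of $I$ with some variables pinned. To test $u\sim_{i,j}u'$, take two copies of $I$ and identify the variables underlying coordinates $1,\dots,i-1,j$. Then pin coordinate $i$ to $u$ in one copy and to $u'$ in the other. So all these relations are computable in polynomial time.

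Now evaluate \eqref{eq:rec} for $i=1,\dots,N-1$ and output $Z(I)=\sum_vw(v)W_{N-1,N}(v)$. This takes polynomially many field operations. Each $W_{i,j}(v)$ is a sum of at most $|X|^N$ products of at most $N$ input weights, so it has polynomial bit length. The same then holds for the intermediate values in each use of \eqref{eq:rec}. \qed

\appendix

\section{The Criterion: Proof of Lemma \ref{lem:criterion}}\label{app:criterion}

We begin with a weighted version of Lov\'asz's argument. No hypothesis about twin elements is needed, because tuples of variables may contain repetitions.

\begin{lemm}\label{lem:lovasz}
Let $\cF$ be any language and let $\ba,\bb\in D^k$. Suppose that $Z(I;\by=\ba)=Z(I;\by=\bb)$ for every instance $I$ and every $k$-tuple $\by$ of its variables. Then some automorphism sends $\ba$ to $\bb$.
\end{lemm}

\begin{proof}
Let $Z^*$ denote the sum over injective assignments only. Grouping assignments by their kernels gives
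\[
Z(I;\by=\ba)=\sum_PZ^*(I/P;\ \by/P=\ba),
\]
where $P$ runs over the partitions of the variables and $/P$ identifies the variables in each part. By induction on the number of variables, $Z^*(I;\by=\ba)=Z^*(I;\by=\bb)$ for all $I$ and $\by$.

Take the instance with variable set $D$ that contains the constraint $(f,\bt)$ exactly $n_{f,\bt}\ge1$ times, for each $f$ and each $\bt\in\supp f$. Take $\by=\ba$. Let $\Sigma_\ba$ and $\Sigma_\bb$ be the sets of permutations of $D$ that map every support onto itself and send $\ba$ to $\ba$ and to $\bb$, respectively. Then
\[
\sum_{\sigma\in\Sigma_\ba}\ \prod_{f,\bt}f(\sigma(\bt))^{n_{f,\bt}}
=\sum_{\sigma\in\Sigma_\bb}\ \prod_{f,\bt}f(\sigma(\bt))^{n_{f,\bt}}
\]
for all positive exponents. As functions of the exponents, the products belonging to distinct positive vectors $(f(\sigma(\bt)))_{f,\bt}$ are linearly independent, by Dedekind's lemma on characters. The identity lies in $\Sigma_\ba$, so its vector must also occur on the right. The corresponding $\sigma\in\Sigma_\bb$ preserves all supports and all positive values, so it is an automorphism.
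\end{proof}

\begin{lemm}\label{lem:rank}
Suppose $\cF$ has a balancing automorphism. Let $T$ be the projection of some $R_I$ onto three lists of coordinates, which may overlap, and write its tuples as $(\by,u,v)$ accordingly. Then the matrix $M(u,v)=\sum_{\by:(\by,u,v)\in T}w(\by)$ is block-rank-$1$.
\end{lemm}

\begin{proof}
An object of $\cF^{\otimes4}$ is a quadruple of objects of $\cF$ of one sort, and its weight is the product of their weights. The projection for $\cF^{\otimes4}$ that corresponds to $T$ is $T^4$. A balancing automorphism $\pi$ permutes $T^4$ and preserves the weight of each entry.

Since $\pi$ acts entrywise, its defining equations also hold when $a,b$ are rows of $M$ and $c,e$ are columns of $M$. So $\pi$ gives a weight-preserving bijection from
\[
\big\{\by:\big(\by,(a,a,b,b),(c,c,c,e)\big)\in T^4\big\}
\quad\text{onto}\quad
\big\{\by:\big(\by,(a,a,b,b),(c,e,c,c)\big)\in T^4\big\}.
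\]
The total weights of these two sets are the two sides of \eqref{eq:quartic}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:criterion}]
Suppose $\cF$ is balanced. Let $\bp,\bq,\bq'$ be as in the proof of Theorem~\ref{thm:main}. Let $\ba$ and $\bb$ list the first and the second components of the pairs in $D^2$, so that $\bp=(\ba,\ba,\bb,\bb)$, $\bq=(\ba,\ba,\ba,\bb)$ and $\bq'=(\ba,\bb,\ba,\ba)$. For any instance $I$ and any tuples $\by,\bz$ of $|D|^2$ variables, \eqref{eq:quartic} and \eqref{eq:power} give
\[
Z_{\cF^{\otimes4}}(I;\by=\bp,\bz=\bq)=Z_{\cF^{\otimes4}}(I;\by=\bp,\bz=\bq').
\]
Lemma~\ref{lem:lovasz}, applied to $\cF^{\otimes4}$, now gives a balancing automorphism.

Conversely, let $\pi$ be a balancing automorphism. Apply Lemma~\ref{lem:rank} with the first list consisting of all $N$ coordinates and the other two consisting of variables. The resulting matrices are those in the definition of balance, so $\cF$ is balanced.

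Finally, let $\varphi(a,b,c)$ be the second entry of $\pi(a,a,b,c)$. The defining equations of $\pi$ give $\varphi(a,b,b)=a$ and $\varphi(a,a,c)=c$. If $\bt^1,\bt^2,\bt^3\in\supp f$, then $(\bt^1,\bt^1,\bt^2,\bt^3)$ lies in $\supp f^{\otimes4}=(\supp f)^4$, and so does its image under $\pi$. Hence $\varphi$ preserves $\supp f$.
\end{proof}

\section{Finding a Mal'tsev Polymorphism: Proof of Theorem \ref{thm:maltsev}}\label{app:maltsev}

\subsection{Reduction to Binary Relations}

Let $D'$ be the disjoint union of $D$ and the sets $\{\Theta\}\times\Theta$, $\Theta\in\Gamma$. Let $\Gamma'$ consist of $D\times D$ and, for each $\Theta$ and each of its coordinates $i$, the relation $\{((\Theta,\bt),t_i):\bt\in\Theta\}$.

A Mal'tsev polymorphism of $\Gamma'$ restricts to one of $\Gamma$. Conversely, one of $\Gamma$ extends to one of $\Gamma'$: let it act entrywise on each $\{\Theta\}\times\Theta$, and define it on the remaining triples in any way that satisfies the Mal'tsev identities. An instance over $\Gamma$ becomes an instance over $\Gamma'$ when we add one variable for each constraint. Pins are singleton unary relations. So the second assertion of Theorem~\ref{thm:maltsev} follows from the first and Theorem~\ref{thm:bd}.

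From now on $\Gamma$ consists of binary relations on a set $D$ of size $d$. It suffices to give an algorithm that works in polynomial time when $\Gamma$ has a Mal'tsev polymorphism. For general $\Gamma$ we run it with a clock and verify its output.

So fix a Mal'tsev polymorphism $\psi$ of $\Gamma$. \emph{It is used only in the analysis.} Call a set or relation \emph{closed} if $\psi$ preserves it. Singletons are closed, and so are intersections, products and projections of closed relations. A \emph{congruence} on a closed set $L\subseteq D$ is a closed equivalence relation on $L$. Its classes are closed, since $\psi(a,a,a)=a$, and $\psi$ induces a Mal'tsev operation on the quotient. We also use the word ``closed'' for relations on such quotients.

A \emph{$k$-instance} consists of a set $V$ of variables, a closed \emph{list} $L_x\subseteq D$ of size at most $k$ for each $x\in V$, and constraints from $\Gamma$. A solution must give each variable a value from its list. The set of solutions is closed.

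\subsection{A Technical Lemma}

A \emph{branching program} over $Q_1\times\dots\times Q_b$ is a directed graph with layers $0,\dots,b$ and a single node in layer $0$. Each node of layer $i-1$ has one arc to layer $i$ for each element of $Q_i$, and the nodes of layer $b$ carry outputs. An input tuple selects a path and hence an output. The \emph{width} is the largest size of a layer. The next lemma identifies nodes by queries, as in automata learning \cite{Ang}. Here one fixed suffix is enough to tell them apart.

\begin{lemm}\label{lem:learn}
Let $Q_1,\dots,Q_b$ be nonempty quotients of closed sets by congruences. Let $g$ be a function on $\prod_iQ_i$ that takes at most $r$ values and whose kernel $\{(\bq,\bq'):g(\bq)=g(\bq')\}$ is closed. Given the sets $Q_i$ and a procedure that evaluates $g$, we can construct a branching program of width at most $r$ for $g$ in polynomial time, with at most $1+r\sum_i|Q_i|$ evaluations.
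\end{lemm}

\begin{proof}
Fix a tuple in $\prod_iQ_i$, and let $\bo$ stand for its suffix of the appropriate length. Let $\bu,\bu'$ be prefixes of equal length with $g(\bu,\bo)=g(\bu',\bo)$, and let $\bs$ be any suffix. The kernel contains the three pairs
\[
\big((\bu,\bs),(\bu,\bs)\big),\qquad\big((\bu,\bo),(\bu,\bo)\big),\qquad\big((\bu,\bo),(\bu',\bo)\big).
\]
Applying $\psi$ to them shows that
\begin{equation}\label{eq:suffix}
g(\bu,\bs)=g(\bu',\bs).
\end{equation}

We build the program layer by layer. Each node stores one prefix $\bu$ and is named by the value $g(\bu,\bo)$. The initial node stores the empty prefix. From a node storing $\bu$, the arc labeled $a$ goes to the node of the next layer named $g(\bu,a,\bo)$. If there is no such node yet, we create it and store $(\bu,a)$ there. By \eqref{eq:suffix} and induction on the length, every prefix $\bu$ leads to the node named $g(\bu,\bo)$. The names in the last layer are therefore the correct outputs.
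\end{proof}

\subsection{Reducing the Size of the Lists}

\begin{lemm}\label{lem:step}
Let $k\ge2$. There is an algorithm that finds a solution of a given $k$-instance, or reports that there is none, using an oracle that decides satisfiability of $(k-1)$-instances. Its running time is bounded by a fixed polynomial in the sizes of $D$, $\Gamma$ and the instance. Every list in every query is closed.
\end{lemm}

\begin{proof}
If some list is empty, there is no solution. Otherwise, order the variables and number the constraints $1,\dots,m$. For each variable $x$ we maintain its list $L_x$ and a congruence $\theta_x$ on $L_x$, which has at least two classes unless $|L_x|=1$. Initially $\theta_x$ is equality. Every class of $\theta_x$ is closed and has at most $k-1$ elements.

Put $Q_x=L_x/\theta_x$, and put $Q_B=\prod_{x\in B}Q_x$ for $B\subseteq V$. Let $S_j\subseteq Q_V$ be the set of tuples of classes that contain a solution of the first $j$ constraints. It is closed, and $Q_V=S_0\supseteq S_1\supseteq\dots\supseteq S_m$.

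The algorithm works in \emph{passes}, each of which processes the constraints in order. A pass may be interrupted by one of two updates, after which a new pass begins:
\begin{itemize}
\item[(a)] Some $L_x$ is replaced by a smaller nonempty closed set, without losing any solution of the whole instance, and $\theta_x$ is reset to equality.
\item[(b)] Some $\theta_x$ is replaced by a strictly coarser congruence that has at least two classes.
\end{itemize}
Each variable undergoes fewer than $d$ updates of type (a), and fewer than $d$ updates of type (b) while its list is unchanged. So there are $O(|V|d^2)$ passes.

After processing $j$ constraints, a pass holds the following data.
\begin{itemize}
\item[$\mathbf{R}_j$:] A set $B\subseteq V$ such that the projection $S_j\to Q_B$ is a bijection. For each $x\in V$, a branching program of width at most $d$ for the map $e_x:Q_B\to Q_x$ that gives coordinate $x$ of the inverse bijection.
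\end{itemize}
For $j=0$ we take $B=V$. Suppose that we hold $\mathbf{R}_{j-1}$ and that constraint $j$ is $\Theta(y,z)$. We proceed in four steps.

\medskip\noindent\emph{Step 1: represent the new constraint.}
For $\bq\in Q_B$, consider the solutions $\sigma$ of the first $j-1$ constraints with $\sigma(x)\in e_x(\bq)$ for all $x$. Let $P(\bq)$ be the set of pairs $(\sigma(y),\sigma(z))$ that they produce. This set is nonempty. We can compute it with at most $d^2$ oracle queries, in which the lists are the classes $e_x(\bq)$, except that the lists of $y$ and $z$ are singletons inside their classes.

The relation $T=\{(\bq,p):p\in P(\bq)\}$ is the image of the closed set of solutions of the first $j-1$ constraints under projections and quotient maps. So it is closed. By \eqref{eq:rect}, any two sets $P(\bq)$ and $P(\bq')$ are equal or disjoint. Hence $P$ takes at most $d^2$ values, and its kernel is the closed relation
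\[
\{(\bq,\bq'):\ (\bq,p)\in T\text{ and }(\bq',p)\in T\text{ for some }p\}.
\]
Lemma~\ref{lem:learn} gives a branching program for $P$. Declare an output accepting if it meets $\Theta$. The program then accepts exactly the closed set $S'=\pr_BS_j$. If $S'$ is empty, report that there is no solution.

\medskip\noindent\emph{Step 2: check the lists.}
For each $x$, run this program in parallel with the one for $e_x$. The product has width at most $d^3$, and a reachability computation in it gives $\pr_xS_j=e_x(S')$. If this is not all of $Q_x$, replace $L_x$ by the union of the classes in $\pr_xS_j$. This is an update of type (a). So we may assume that $\pr_xS_j=Q_x$ for every $x$.

\medskip\noindent\emph{Step 3: check the congruences.}
Let $x_1,\dots,x_b$ be the variables of $B$ in order. For $a,a'\in Q_{x_i}$, write $a\sim_ia'$ if there is a prefix $\bu$ such that both $(\bu,a)$ and $(\bu,a')$ extend to members of $S'$. Delete from the program all nodes and arcs that lie on no accepting path. Then $a\sim_ia'$ exactly when some remaining node of layer $i-1$ has arcs labeled $a$ and $a'$. So we can compute $\sim_i$.

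The relation $\sim_i$ is closed and symmetric, and it is reflexive by Step~2. By \eqref{eq:rect}, applied to the projection of $S'$ onto its first $i$ coordinates, if $(\bu,a)$ extends to a member of $S'$ and $a\sim_ia'$, then $(\bu,a')$ extends too. It follows that $\sim_i$ is an equivalence relation, and that the possible next entries after any extendable prefix of length $i-1$ form exactly one of its classes.

If some $\sim_i$ is neither equality nor the full relation, replace $\theta_{x_i}$ by the inverse image of $\sim_i$ in $L_{x_i}^2$. This is an update of type (b).

\medskip\noindent\emph{Step 4: change coordinates.}
Otherwise, let $B'$ consist of those $x_i$ for which $\sim_i$ is full. As we walk through the pruned program, every value is available at a variable of $B'$, and exactly one value is available at each other variable of $B$. So the projection $S'\to Q_{B'}$ is a bijection, and the walk computes its inverse.

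The projection $S_j\to S'$ is also a bijection, and the old programs compute its inverse. We can therefore evaluate the new coordinate maps $e'_x:Q_{B'}\to Q_x$ in polynomial time. The graph of $e'_x$ is a projection of $S_j$, so its kernel is closed. Lemma~\ref{lem:learn} gives a program of width at most $d$ for each $e'_x$. We discard the old programs and now hold $\mathbf{R}_j$.

\medskip
All widths are bounded independently of $j$, so each pass takes polynomial time. If a pass reaches $\mathbf{R}_m$, choose any element of $Q_B$ and compute the corresponding tuple of classes in $S_m$. These classes contain a solution. We find one by replacing the classes with singletons, one variable at a time, using the oracle.
\end{proof}

\subsection{Construction of the Polymorphism}

For each triple $\tau\in D^3$ we maintain a set $K(\tau)\subseteq D$ of candidates, subject to the invariant
\begin{equation}\label{eq:inv}
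K(\tau)\text{ is closed and contains }\psi(\tau).
\end{equation}
Initially $K(a,b,b)=K(b,b,a)=\{a\}$, and $K(\tau)=D$ for all other triples. The sets will only shrink.

For $1\le k\le d$, let $J_k$ be the following $k$-instance. Its variables are the triples $\tau$ with $|K(\tau)|\le k$, and the list of $\tau$ is $K(\tau)$. For $\Theta\in\Gamma$ and variables $\tau,\tau'$, it contains the constraint $\Theta(\tau,\tau')$ whenever $(\tau_i,\tau'_i)\in\Theta$ for $i=1,2,3$. This instance has polynomial size. By \eqref{eq:inv}, the restriction of $\psi$ is a solution.

Extend any solution of $J_k$ arbitrarily to all of $D^3$. The result is a Mal'tsev operation, because the triples in the Mal'tsev identities are variables of $J_k$ with the correct singleton lists. For $k=d$ it is a polymorphism of $\Gamma$.

We compute such operations $\varphi_1,\dots,\varphi_d$ in order. The lists of $J_1$ are singletons, so $\varphi_1$ is immediate. Given $\varphi_{k-1}$, we solve $J_k$ by Lemma~\ref{lem:step}. We must answer its queries, each of which has closed lists $L_x$ of size at most $k-1$. There are two cases.

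\begin{enumerate}
\item \emph{For some $x$ and some $\tau\in L_x^3$, we have $K(\tau)\not\subseteq L_x$.} Replace $K(\tau)$ by $K(\tau)\cap L_x$. Since $L_x$ is closed, it contains $\psi(\tau)$, so \eqref{eq:inv} still holds. Abandon the current computation and begin again at $k=1$ with the new sets.

\item \emph{For every $x$ and every $\tau\in L_x^3$, we have $K(\tau)\subseteq L_x$.} Then each such $\tau$ is a variable of $J_{k-1}$, and $\varphi_{k-1}(\tau)\in K(\tau)\subseteq L_x$. So $\varphi_{k-1}$ preserves every list. By the constraints of $J_{k-1}$, it also preserves $\Theta\cap(L_x\times L_y)$ for every constraint $\Theta(x,y)$ of the query. Replace each constraint by this restriction, which does not change the solutions, and answer the query by Theorem~\ref{thm:bd} with the operation $\varphi_{k-1}$.
\end{enumerate}

Each restart decreases $\sum_\tau|K(\tau)|$, so there are at most $d^4$ restarts. Between restarts we use Lemma~\ref{lem:step} at most $d$ times. Each query is answered in polynomial time from a stored table, with no recursive call. The total time is therefore polynomial, and the last run ends with a Mal'tsev polymorphism $\varphi_d$. \qed

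\section{Homogeneity: Proofs of Lemmas \ref{lem:homog} and \ref{lem:rec}}\label{app:homog}

Throughout this appendix $\cF$ is balanced. By Lemma~\ref{lem:criterion}, it has a balancing automorphism, and its supports have a Mal'tsev polymorphism. The latter acts entrywise on each sort and preserves every projection of every $R_I$. So these projections satisfy \eqref{eq:rect}.

\subsection{Proof of Lemma \ref{lem:rec}}

Let $T=\pr_{1,\dots,i,j}R$, with tuples written $(\by,u,v)$ where $\by\in X^{i-1}$. Put
\[
M(u,v)=\sum_{\by:(\by,u,v)\in T}w(\by).
\]
The support of $M$ is $\pr_{i,j}R$, and $M$ is block-rank-$1$ by Lemma~\ref{lem:rank}.

Fix $\by$ and $v$, and suppose that $\{u:(\by,u,v)\in T\}$ is nonempty. By \eqref{eq:rect}, this set equals $\{u':u\sim_{i,j}u'\}$ for each of its elements $u$. So the numbers $1/\nu_{i,j}(u)$ sum to $1$ over it. Multiplying by $w(\by)$ and summing over $\by$ gives
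\begin{equation}\label{eq:col}
\sum_{u\in\pr_iR}\frac{M(u,v)}{\nu_{i,j}(u)}=W_{i-1,j}(v).
\end{equation}
The same argument, with the last two coordinates of $T$ exchanged, gives positive integers $\nu'(v)$ such that
\begin{equation}\label{eq:row}
\sum_{v\in\pr_jR}\frac{M(u,v)}{\nu'(v)}=W_{i-1,i}(u).
\end{equation}

Now fix $v\in\pr_jR$. The rows $u$ with $M(u,v)>0$ are proportional to one another. By \eqref{eq:row}, the ratio of two such rows equals the ratio of their values of $W_{i-1,i}$. So there is a number $\gamma>0$ such that $M(u,v)=\gamma\,W_{i-1,i}(u)$ whenever $(u,v)\in\pr_{i,j}R$.

By \eqref{eq:col}, $W_{i-1,j}(v)$ is $\gamma$ times the denominator in \eqref{eq:rec}. Also $W_{i,j}(v)=\sum_uw(u)M(u,v)$ is $\gamma$ times the numerator. Eliminating $\gamma$ proves the lemma. \qed

\subsection{Marginals of One Variable}

Fix a stable coloring $\chi$. Call a function on $X$ \emph{$\chi$-constant} if it is constant on each color class. The weight $w$ is one such function. An invariant binary relation $E$ is a union of $\equiv$-classes, so stability gives
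\begin{equation}\label{eq:stable}
h\text{ is $\chi$-constant}\quad\Longrightarrow\quad v\mapsto\sum_{u:(u,v)\in E}h(u)\ \text{ is $\chi$-constant}.
\end{equation}

\begin{lemm}\label{lem:marginal}
For every instance $I$ and every variable $x$, the function $a\mapsto Z(I;x=a)$, extended by zero outside $D$, is $\chi$-constant.
\end{lemm}

\begin{proof}
Order the coordinates of $R=R_I$ so that $x$ is last. The function in question is then $W_{N-1,N}$. We show by induction on $i$ that $W_{i,j}$ is $\chi$-constant for all $j>i$.

For $i=0$, apply \eqref{eq:stable} with $h=1$ to the invariant relation $\{(v,v):v\in\pr_jR\}$. This also shows that $\pr_jR$ is a union of color classes.

Let $i\ge1$. The relation $\sim_{i,j}$ is invariant, since an endomorphism can be applied to both witnessing tuples. So $\nu_{i,j}$ is $\chi$-constant by \eqref{eq:stable}. By the induction hypothesis, the functions $W_{i-1,i}\cdot w$ and $W_{i-1,i}/\nu_{i,j}$ are $\chi$-constant as well, where the latter is taken to be zero outside $\pr_iR$.

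Applying \eqref{eq:stable} to the invariant relation $\pr_{i,j}R$, we see that both sums in \eqref{eq:rec} are $\chi$-constant functions of $v$. So is $W_{i-1,j}$. Hence $W_{i,j}$ is $\chi$-constant on $\pr_jR$, and it vanishes elsewhere.
\end{proof}

\subsection{Proof of Lemma \ref{lem:homog}}

By Lemma~\ref{lem:lovasz}, it suffices to prove that $Z(I;\by=\ba)=Z(I;\by=\bb)$ for every instance $I$ and every tuple $\by=(y_1,\dots,y_k)$ of its variables. Since $\ba\equiv\bb$ and projections of $R_I$ are invariant, the two numbers are both zero or both positive. Assume that they are positive.

Put $G_0=Z(I)$, and for $1\le i\le k$ put
\[
G_i(c_1,\dots,c_i)=Z(I;y_1=c_1,\dots,y_i=c_i),\qquad\mu_i(c)=Z(I;y_i=c).
\]
View $G_i$ as a matrix whose rows are indexed by $(c_1,\dots,c_{i-1})$ and whose columns are indexed by $c_i$. It is block-rank-$1$ because $\cF$ is balanced. Its row sums are given by $G_{i-1}$ and its column sums by $\mu_i$.

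Let $E_i$ be the set of pairs of columns that are both positive in some row, that is, that belong to the same block. This relation is invariant, because the support of $G_i$ is. In a positive rank-one block, an entry divided by its row sum equals its column sum divided by the sum of the block. So for every positive entry,
\[
\frac{G_i(c_1,\dots,c_i)}{G_{i-1}(c_1,\dots,c_{i-1})}=\lambda_i(c_i),
\qquad\text{where }\ \lambda_i(c)=\frac{\mu_i(c)}{\sum_{u:(u,c)\in E_i}\mu_i(u)}.
\]
By Lemma~\ref{lem:marginal} and \eqref{eq:stable}, the numerator and the denominator of $\lambda_i$ are $\chi$-constant. Since $\chi(a_i)=\chi(b_i)$, we get $\lambda_i(a_i)=\lambda_i(b_i)$. Multiplying over $i$ gives
\[
Z(I;\by=\ba)=Z(I)\prod_{i=1}^k\lambda_i(a_i)=Z(I)\prod_{i=1}^k\lambda_i(b_i)=Z(I;\by=\bb).
\]
This proves Lemma~\ref{lem:homog} and completes the proof of Theorem~\ref{thm:main}. \qed

\end{document}
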